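\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
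\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Non-commutative Tamagawa numbers of rank-one motives]{On Soul\'e-Stark elements and non-commutative\\ Tamagawa numbers of rank-one motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, at odd primes, the Rubin-Stark and Soul\'e-Stark Conjectures imply the equivariant Tamagawa Number Conjecture for $\Gm$ over every finite Galois extension of number fields. Under the usual vanishing condition on Galois cohomology, they also imply it for the base change of a rank-one motive to any finite Galois extension. We assume no main conjecture, no vanishing of $\mu$-invariants and no non-abelian congruences. We also prove, unconditionally, that the Perrin-Riou-Stark Conjecture of B\"uy\"ukboduk and Lei is false.
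\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and $M$ a rank-one motive over a number field $K$. If the Rubin-Stark Conjecture \cite{Ru} holds, then Rubin-Stark elements can be twisted by the character of the $p$-adic realization of $M$. The \textit{Soul\'e-Stark Conjecture} of Bullach, Burns and Sano \cite{BBS} asserts that the result is the Bloch-Kato element of $M$.

In \cite[Thm.~3.22]{BBS} the equivariant Tamagawa Number Conjecture (eTNC) for $M$ is deduced from this conjecture, the higher-rank main conjecture for $\Gm$, and the vanishing of a second cohomology group. The main conjecture is in turn derived from the Rubin-Stark Conjecture for a restricted set of characters and, in general, under a hypothesis on $\mu$-invariants \cite[Thms.~4.2 and 4.4]{BBS}. Bullach and Burns \cite{BB} have since developed an Euler system argument that avoids $\mu$-invariants (see also \cite{BBDS} and \cite{SK}). In all of these results the coefficients are commutative.

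For non-commutative coefficients, Huber and Kings \cite{HK} and Fukaya and Kato \cite{FK} proposed to twist the zeta elements of $\Gm$ over arbitrary Galois extensions, and Burns and Sano \cite{BS} formulated the corresponding main conjecture. By the work of Ritter and Weiss \cite{RW3} and Kakde \cite{Ka}, such a conjecture involves, besides its abelian cases, congruences between the zeta elements of different base fields. Their proofs of these congruences use Hilbert modular forms and are confined to totally real fields.

In this article we show that the congruences over all number fields follow from the conjectures considered in \cite{BBS}, each of which only concerns an abelian extension. Our main result is Theorem \ref{main}. It states that the Rubin-Stark Conjecture and the Soul\'e-Stark Conjecture for the first Tate twist imply the $p$-part of the eTNC for $\Gm$ over \textit{every} finite Galois extension. It then extends \cite[Thm.~3.22]{BBS} to the base change of $M$ to any finite Galois extension, with no main conjecture among the hypotheses. The consequences for CM abelian varieties are given in Corollary \ref{cm}.

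The proof has two stages. The first (\S\ref{abelian}--\S\ref{logstep}) only uses the Rubin-Stark Conjecture, and establishes the eTNC for $\Gm$ up to $p$-th roots of unity. Its key point is that abelian subquotients of $G_\Q$ separate conjugacy classes modulo $p$, except inside decomposition groups, and that these can be realised over totally real fields.

The remaining roots of unity are measured by Galois automorphisms that we call \textit{transfer defects}. Multiplying a Rubin-Stark element by an automorphism does not affect its integrality, and so the second stage needs a different idea. We show in \S\ref{defects} that a transfer defect is unchanged by twisting by characters of order prime to $p$. We then show in \S\ref{fe}, using the Soul\'e-Stark Conjecture and the functional equation, that twisting by the Teichm\"uller character inverts it. Since its order is odd, it is trivial.

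Finally, in \S\ref{prs} we show that the exterior bidual in \cite[Thm.~4.2]{BBS} cannot be replaced by an exterior power. This disproves the Perrin-Riou-Stark Conjecture of B\"uy\"ukboduk and Lei \cite{BL} (see Theorem \ref{counter}). That result is unconditional, whereas Theorem \ref{main} is an implication between open conjectures. We do not treat the prime $2$.

\section{Zeta elements and Soul\'e-Stark elements}

We fix an odd prime $p$ and an isomorphism $\C\cong\C_p$. For a profinite group $G$ we write $G(p)$ for its maximal pro-$p$ quotient and $R(G)$ for its ring of virtual characters with open kernel. We write $\omega$ for the Teichm\"uller character, $\Q_\infty$ for the cyclotomic $\Z_p$-extension of $\Q$, and set $\Gamma=\Gal(\Q_\infty/\Q)$. `Almost all $\rho$' means all but finitely many characters $\rho$ of $\Gamma$ of finite order. A place is \textit{tame} if it is finite and prime to $p$.

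\subsection{Leading terms}

Let $L/K$ be a finite Galois extension with group $G$, and let $S$ contain the archimedean, $p$-adic and ramified places. The complex
\[ C_{L,S}=\mathrm{R}\Hom_{\Z_p}(\mathrm R\Gamma_c(\cO_{L,S},\Z_p),\Z_p[-3])\]
is perfect over $\Z_p[G]$ with zero Euler characteristic. Its determinant therefore has trivialisations $b$, which form a torsor under $K_1(\Z_p[G])$. The Dirichlet regulator and the leading terms $L_S^*(\phi^\vee,0)$ define the zeta element of $L/K$. For $\phi\in R(G)$, let $\lambda_b(\phi)\in\C_p^\times$ be the ratio of the $\phi$-components of the zeta element and of $b$.

The $p$-part of the eTNC for $(h^0(L),\Z[G])$ asserts that $\lambda_b$ belongs to $\Det(\Z_p[G]^\times)$, where $\Det(x)(\phi)=\det(x\mid\phi)$. The class of $\lambda_b$ modulo this group is independent of $S$ and $b$ and is compatible with subgroups and quotients \cite{BF}. Since units lift along surjections of $p$-adic group rings, we can fix a single homomorphism
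\[\lambda\colon R(G_\Q)\to\C_p^\times\]
that represents these classes for all $L/\Q$.

Let $\nu$ be any homomorphism $R(G)\to\C_p^\times$, with $G$ profinite. For an open subgroup $U$ we set $\nu_U=\nu\circ\Ind_U^G$, and write $\nu_K$ if $U=G_K$. For a finite abelian quotient $A$ of $U$ we define $\nu_A\in\C_p[A]^\times$ by $\psi(\nu_A)=\nu_U(\psi)$, and write $\nu_{F/K}$ if $A=\Gal(F/K)$. We call $\nu$ \textit{admissible} if every $\nu_A$ lies in $\Z_p[A]^\times$, and \textit{determinantal} if $\nu=\Det(x)$ with $x\in\Z_p[[G]]^\times$. By compactness, the second property can be tested on finite quotients.

Our aim is to prove that $\lambda$ is determinantal. The analytic class number formula gives
\begin{equation}\label{cnf}
\lambda_K(1)\in\Z_p^\times\quad\text{for every number field }K.
\end{equation}
For a finite set $\Sigma$ of places of $K$, let $X_{F,\Sigma}$ be the degree zero part of the free $\Z_p$-module on the places of $F$ above $\Sigma$.

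\begin{lemma}\label{rs}
Assume the $p$-part of the Rubin-Stark Conjecture for all abelian extensions of $K$. Let $F/K$ be finite abelian with group $G$, and let $\Sigma$ be a non-empty finite set of finite places that contains those ramified in $F$. Then $\lambda_{F/K}\cdot\Fitt^0_{\Z_p[G]}(X_{F,\Sigma})\subseteq\Z_p[G]$.
\end{lemma}

\begin{proof}
It suffices to treat the component of a character $\chi$ of order prime to $p$. We may then assume that $F$ is the compositum of a $p$-extension and the field cut out by $\chi$. Each archimedean place now either splits in $F$ or contributes nothing to the $\chi$-component.

Fix a smoothing set $T$. Let $W$ consist of the split archimedean places and of enough completely split finite places outside $\Sigma$ that the $(S,T)$-class group of $F$ vanishes, where $S=S_\infty\cup\Sigma\cup W$. The top cohomology of the $T$-modified complex of \cite{BKS} is then $X_{F,S}$, whose $\chi$-component is that of $X_{F,\Sigma}\oplus\Z_p[G]^{|W|}$. By the computation that proves \cite[Thm.~7.5]{BKS}, the values of the Rubin-Stark element for $(S,T,W)$ on exterior products of integral functionals generate $\lambda_{F/K}\Fitt^{|W|}(X_{F,S})$. The conjecture says that these values are integral.
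\end{proof}

\subsection{Soul\'e-Stark elements}

Let $M$ be a rank-one motive over $F$ with coefficients in $R$, and $T\subset V_p(M)$ a stable lattice that is free over an order $\cR_p$ of $\Q_p\otimes R$. Choose an abelian $p$-adic Lie extension of $F$ that contains $\Q_\infty$ and through which the character $\chi_T$ of $T$ factors. The main conjecture \cite[Conj.~3.21]{BBS} provides a basis $\fz$ of the determinant over its Iwasawa algebra that maps to the Rubin-Stark elements. Such a basis exists whenever the Rubin-Stark Conjecture holds over $F$, by Corollary \ref{imc} below.

Base change along $\chi_T$ gives a basis $\tw_T(\fz)$ of the determinant for $T$. There is a natural map $\pi_T$ from this determinant to $\Q_p\otimes\bigwedge^rH^1(\cO_{F,S},T^*(1))$, where $r$ is the basic rank. (We suppress the bases of Betti cohomology.) Call a component of $V_p(M)$ \textit{regular} if $H^0$ and $H^2$ of $\cO_{F,S}$ with coefficients in its Kummer dual vanish. The map $\pi_T$ is injective on regular components and zero on those where $H^2\neq0$.

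The Bloch-Kato element is the image under $\pi_T$ of the zeta element of $M$. The Soul\'e-Stark element is $\pi_T(\tw_T(\fz))$ (cf.\ \cite[Lem.~3.26]{BBS}). We take this formula as its definition, since it needs no hypothesis on torsion. On regular components, the Soul\'e-Stark Conjecture \cite[Conj.~3.18]{BBS} therefore states that
\begin{equation}\label{ss}
\tw_T(\fz)\text{ is the zeta element of }M.
\end{equation}

\subsection{Statement of the main result}

\begin{hypothesis}\label{hyp}\
\begin{enumerate}
\item The $p$-part of the Rubin-Stark Conjecture holds for all finite abelian extensions of number fields.
\item For every number field $F$ and linear character $\psi$ of $G_F$, the Soul\'e-Stark Conjecture holds on the regular components of $h^0(F)(1)\otimes\psi$.
\end{enumerate}
\end{hypothesis}

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, and let $L/K$ be any finite Galois extension of number fields, with group $G$.
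\begin{enumerate}
\item The $p$-part of the eTNC holds for $(h^0(L),\Z[G])$.
\item Let $M$ be a rank-one motive over $K$, with $T$ and $\cR_p$ as above, whose base change $M_L$ has only regular components. Assume the Soul\'e-Stark Conjecture for $M_F\otimes\psi$ whenever $K\subseteq F\subseteq L$ and $\psi$ is a linear character of $\Gal(L/F)$. Then the eTNC holds for $(M_L,\cR_p[G])$.
\end{enumerate}
\end{theorem}

\begin{remark}
In Hypothesis \ref{hyp}\,(i) the conjecture is meant as stated in \cite{Ru}, so that the split places may be finite. This hypothesis is necessary for claim (i), by \cite{BKS}. Hypothesis \ref{hyp}\,(ii) is an explicit reciprocity law for Rubin-Stark elements. Its relation to a conjecture of Solomon is explained in \cite[Prop.~5.1]{BBS}. Claim (i) needs no condition on trivial zeros, and neither Leopoldt's Conjecture nor the Gross-Kuz'min Conjecture is used.
\end{remark}

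\subsection{Characters with prescribed local components}

By the Grunwald-Wang Theorem \cite[Ch.~X, Thm.~5]{AT}, linear characters at finitely many places are the local components of a global linear character. If they have a common odd exponent, it can be chosen with that exponent, and in general the exponent need at most be doubled. We also need the following variant.

\begin{lemma}\label{gw}
Let $\psi$ be a linear character of $G_K$ that is non-trivial on $G_{K(\mu_{p^\infty})}$, and $S_0$ a finite set of finite places containing those above $p$. Then homomorphisms $G_{K_v}\to\Z/p^n$ for $v\in S_0$ extend to a homomorphism $G_K\to\Z/p^n$ unramified outside $S_0\cup Q$, where $\psi$ is unramified and non-trivial at each place of $Q$, and $|Q|$ is bounded independently of $n$.
\end{lemma}

\begin{proof}
By Poitou-Tate duality it suffices that no class $x$ of order $p$ in $H^1(\cO_{K,S_0},\mu_{p^n})$ vanishes at all places of $Q$. The number of classes of order $p$ is bounded. As $p$ is odd, each restricts to a non-zero homomorphism on $G_{K(\mu_{p^n})}$. For each $x$, put in $Q$ a place whose Frobenius lies in this group but in neither $\ker x$ nor $\ker\psi$.
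\end{proof}

\section{Abelian extensions}\label{abelian}

\subsection{The main conjecture}

Call a linear character $\psi$ of $G_K$ \textit{exceptional} if it occurs in $X_{F,S_p}$, where $F$ is the field it cuts out and $S_p$ is the set of $p$-adic places. A character that is non-trivial on every $p$-adic decomposition group is not exceptional. In particular, $\psi\rho$ is non-exceptional for almost all $\rho$.

\begin{proposition}\label{interp}
Assume the $p$-part of the Rubin-Stark Conjecture for all abelian extensions of $K$. Then there is a unit $\lambda_K^\natural$ of $\Z_p[[G_K^\ab]]$ with $\psi(\lambda^\natural_K)=\lambda_K(\psi)$ for all non-exceptional $\psi$.
\end{proposition}

\begin{proof}
Let $F/K$ be finite abelian, let $F_n$ be the layers of $F\Q_\infty$ and set $\Lambda=\Z_p[[\Gal(F\Q_\infty/K)]]$. Let $\Sigma$ consist of the $p$-adic and the finite ramified places. An open subgroup acts trivially on the finitely generated $\Z_p$-module $X=\varprojlim X_{F_n,\Sigma}$. So $\Fitt^0_\Lambda(X)$ contains an element $e_0=(\gamma-1)^m$, where $\gamma$ generates an open subgroup isomorphic to $\Z_p$. By Lemma \ref{rs} there is an element $\lambda^\natural$ of $\Lambda[1/e_0]$ such that $e\lambda^\natural=(e\lambda_{F_n/K})_n\in\Lambda$ for all $e\in\Fitt^0_\Lambda(X)$.

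For a linear character $\psi$, set $\cO=\Z_p[\psi]$ and specialise $\lambda^\natural$ along $\sigma\mapsto\psi(\sigma)\sigma|_{\Q_\infty}$. We obtain a fraction $\ell_\psi$ over $\cO[[\Gamma]]$, whose denominator is a power of $\gamma'-1$ for some $\gamma'\ne1$. It is characterised by $\ell_\psi(\rho)=\lambda_K(\psi\rho)$ for almost all $\rho$. If $\psi\rho$ is non-exceptional and $F$ is the field it cuts out, then it does not occur in $X$. In that case $\ell_\psi$ has no pole at $\rho$ and its value there is $\lambda_K(\psi\rho)$.

We claim that $\ell_\psi\in\cO[[\Gamma]]$. For $v\mid p$ set $H_v=G_{K_v}\cap G_{\Q_\infty}$. Some character $G_{K_v}\to\Z_p$ is surjective on $H_v$, because $K_v$ has a $\Z_p^2$-extension containing the cyclotomic one. If $\psi$ is non-trivial on every $H_v$, then $\ell_\psi$ has no poles and the claim holds. Otherwise, choose a character $\delta$ of $G_K$ of order $p^n$ that is trivial on $H_v$ if $\psi(H_v)\ne1$, and has order $p^n$ on $H_v$ if $\psi(H_v)=1$. Then $\ell_{\psi\delta^i}$ has no poles, and so is integral, for $0<i<p^n$. By orthogonality of characters,
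\[\sum_{i=0}^{p^n-1}\ell_{\psi\delta^i}=p^ny,\]
where the denominator of $y$ is a distinguished polynomial. Let $e$ be a distinguished denominator of $\ell_\psi$. Then $p^ney$ is integral, so $ey$ is integral, and so $e\ell_\psi\in(e,p^n)$. Since $n$ is arbitrary, the claim follows.

Hence $\lambda^\natural\in\Lambda[1/p]\cap\Lambda[1/e_0]=\Lambda$. For large $n$, the characters of $\Gal(F_{n+1}/K)$ that do not factor through $F_n$ are non-exceptional. The product of their values on $\lambda^\natural$ is a unit by \eqref{cnf}, so each value is a unit. Every local factor of $\Lambda$ has such a character, and so $\lambda^\natural\in\Lambda^\times$. These units are compatible as $F$ varies.
\end{proof}

\begin{corollary}\label{imc}
Under the same assumption, \cite[Conj.~3.21]{BBS} holds with $\mathfrak A=\Lambda\eps$ for every extension $L_\infty/K$ and idempotent $\eps$ for which it is formulated.
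\end{corollary}

\begin{proof}
The zeta element of each finite layer $F$ is $\lambda_{F/K}b_F$, for a compatible family of bases $b_F$. Its projection to the exterior power is the Rubin-Stark element. As $S\supseteq S_p$, this projection kills the components of exceptional characters. The required basis is therefore $\lambda_K^\natural\cdot(b_F)_F$.
\end{proof}

\begin{remark}
The closest earlier result is \cite[Thm.~10.4]{BB}, which concerns $p>3$ and characters other than $1$ and $\omega$. Unlike the above argument, it only uses the Rubin-Stark elements attached to archimedean places.
\end{remark}

\subsection{Exceptional characters}

\begin{lemma}\label{brauer}
Let $G$ be finite and $N$ a normal subgroup with $G/N$ cyclic. Let $J\subseteq R(G)$ be spanned by the characters $\Ind_H^G\psi$ with $\psi$ linear and non-trivial on $H\cap N$. Then $R(G)=R(G/N)+J$.
\end{lemma}

\begin{proof}
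Suppose first that $G$ is soluble, and let $\phi$ be irreducible and non-trivial on $N$. We show that $\phi\in J$. We may assume that $\phi$ is faithful, and choose an abelian normal subgroup $A\ne1$ of $G$ inside $N$. By Clifford theory we reduce to the case that $A$ acts by a non-trivial character. Brauer's Theorem for $G/A$ then writes $\phi$ in terms of linear characters of subgroups containing $A$ that extend this character.

For general $G$, let $c$ be a coset of $N$. Consider the equivalence relation on $c$ generated by $N$-conjugacy and by lying in a common soluble subgroup. We claim there is only one class, and argue by induction on $|G|$. If $N$ contains a non-trivial soluble normal subgroup of $G$, we pass to the quotient. Otherwise fix a prime $\ell$. For an $\ell$-subgroup $Q\neq1$ of $N$, the set $c\cap N_G(Q)$ lies in one class by induction. If it is non-empty then, by the Frattini argument, one of its elements normalises a Sylow $\ell$-subgroup of $N_N(Q)$. Iterating up to a Sylow subgroup of $N$, we see that all elements of $c$ that normalise a non-trivial $\ell$-subgroup of $N$ lie in one class. Every other class is a union of $N$-orbits with stabilisers of order prime to $\ell$. As $|c|=|N|$, the size of every class is thus divisible by the $\ell$-part of $|N|$. This holds for all $\ell$, which proves the claim.

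By Brauer's Theorem, $R(G)/J$ is generated by characters $\Ind_H^G\psi$ with $H$ soluble and $\psi$ a character of $HN/N$. By the soluble case we may replace $H$ by $\langle h\rangle$ for any $h\in H$ that generates $HN/N$. By the claim, the class of $\Ind_H^G\psi$ therefore only depends on $HN$ and $\psi$. Fix $g$ generating $G/N$ and take $H\subseteq\langle g\rangle$. We find that $R(G)/J$ is generated by the $[G:N]$ characters $\Ind_{\langle g\rangle}^G\psi$, with $\psi$ a character of $G/N$. Its surjection $\phi\mapsto\phi^N$ onto $R(G/N)$ is therefore bijective.
\end{proof}

\begin{proposition}\label{adm}
Under Hypothesis \ref{hyp}\,(i), $\lambda$ is admissible.
\end{proposition}

\begin{proof}
Let $\phi\in R(G_\Q)$. By Brauer's Theorem and Proposition \ref{interp}, a unique unit power series has value $\lambda(\phi\rho)$ at almost all $\rho$. Let $\lambda^\natural(\phi)$ be its value at $\rho=1$. Then $\lambda^\natural$ is an admissible homomorphism, and we show $\lambda=\lambda^\natural$. Characters of $\Gal(\Q(\mu_{p^\infty})/\Q)$ are non-exceptional. By Lemma \ref{brauer} it therefore suffices to treat $\Ind\psi$, where $\psi$ is a linear character of some $G_K$ that is non-trivial on $G_{K(\mu_{p^\infty})}$. We may assume that $\psi$ is exceptional.

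Use Lemma \ref{gw} to choose a character $\delta$ of order $p^n$ with the following local components. At the $p$-adic places where $\psi$ is trivial, $\delta$ is unramified of order $p^n$. At the other $p$-adic places, and at the finite places where $\psi$ ramifies, $\delta$ is trivial. Then $\psi\delta^i$ is non-exceptional for $0<i<p^n$.

Let $F$ be cut out by $\psi$ and $\delta$. We can choose $\Sigma$ in Lemma \ref{rs} of bounded size, such that the decomposition group of each $v\in\Sigma$ contains an element $\sigma_v$ with $\psi(\sigma_v)\neq1$. The module $X_{F,\Sigma}$ has $|\Sigma|+1$ generators, so its Fitting ideal contains $e=\prod_v(1-\sigma_v)^{|\Sigma|+1}$. The element $e(\lambda_{F/K}-\lambda^\natural_{F/K})$ is integral, so the sum of its values at the $\psi\delta^i$ is divisible by $p^n$. Only the value at $\psi$ can be non-zero, and the valuation of $\psi(e)$ is bounded. The result follows on letting $n$ grow.
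\end{proof}

\section{Integral logarithms}

In this section $\nu$ is an admissible homomorphism on $R(G)$. By Brauer's Theorem it is $G_{\Q_p}$-equivariant and takes values in $\overline\Z_p^\times$.

\subsection{Class functions}

Let $\cC(G)$ be the ring of locally constant class functions $G\to\Z_p$. We extend $\log\nu$ linearly to all locally constant class functions, and set
\[\cL_\nu(f)=(\log\nu)(f-p^{-1}\Psi f),\qquad\text{where }(\Psi f)(g)=f(g^p).\]
This is the integral logarithm of Oliver and Taylor \cite{OT}. It maps $\cC(G)$ to $\Q_p$. The dual of their modified restriction map is
\[(\Ind'_Uf)(g)=\sum_{o}f(x_o^{-1}g^{|o|}x_o).\]
Here $o$ runs over the orbits of $g$ on $G/U$ whose length is a power of $p$, and $x_oU\in o$. An orbit of length $p^k>1$ splits into $p$ orbits of $g^p$, each with the same summand. Hence $(1-p^{-1}\Psi)\Ind'_U=\Ind_U(1-p^{-1}\Psi)$, and so
\begin{equation}\label{res}
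\cL_{\nu_U}(f)=\cL_\nu(\Ind_U'f).
\end{equation}
Let $\cA(G)\subseteq\cC(G)$ be spanned by the functions $\Ind_Uf$ with $U$ open and $f\in\cC(U^\ab)$. It is a subring by Mackey's formula.

\begin{lemma}\label{ind}\
\begin{enumerate}
\item One has $\cL_\nu(\cA(G))\subseteq\Z_p$.
\item If $G$ is finite, then $\cC(G)$ is spanned by the modules $\Ind'_H\cC(H)$, where $H$ is the direct product of a cyclic group of order prime to $p$ and a $p$-group.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a finite abelian quotient of $U$, and $\Phi$ the endomorphism of $\Z_p[A]$ induced by $a\mapsto a^p$. For $f\in\cC(A)$ one has $\cL_{\nu_U}(f)=p^{-1}f(\log(\nu_A^p/\Phi\nu_A))\in\Z_p$. By \eqref{res}, it therefore suffices for (i) to write $\Ind'_Uf-\Ind_Uf$ as a sum of functions $\Ind'_{U'}f'$ with $f'\in\cC(U'^{\ab})$.

Let $Y$ be the $G$-set of $p$-cycles in the symmetric group of $G/U$. For $y\in Y$, choose $xU$ in its support. For $h$ in the stabiliser $G_y$, set $f_y(h)=f(x^{-1}h^px)$ if $h$ acts as $y$ on the support, and $f_y(h)=0$ otherwise. In the first case $h^p$ is the transfer of $h$ to the pointwise stabiliser of the support, so $f_y$ factors through $G_y^\ab$. On an orbit of $g$ of length $p^{j+1}$, the cycles of $g^{p^j}$ form one orbit of $g$ on $Y$, of length $p^j$. Hence $\Ind'_Uf-\Ind_Uf=\sum_{y\in G\backslash Y}\Ind'_{G_y}f_y$.

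For (ii), take $g\in G$ and let $H$ be generated by $g$ and a Sylow $p$-subgroup of its centraliser. Then $\Ind'_H1_{\{g\}}$ is a unit multiple of the characteristic function of the class of $g$, plus a function supported on elements whose $p$-part has larger order than that of $g$. We conclude by descending induction.
\end{proof}

\subsection{Determinantal homomorphisms}

For a linear character $\chi$ of $U$ of order prime to $p$, define $\nu_{U,\chi}$ on $R(U(p))$ by $\phi\mapsto\nu_U(\chi\phi)$. The following result is analogous to the reduction made by Ritter and Weiss in \cite{RW1}.

\begin{proposition}\label{det}
Let $G$ be finite.
\begin{enumerate}
\item If every $\nu_{U,\chi}$ lies in $\Det(\Z_p[\chi][U(p)]^\times)$, then $\nu$ is determinantal.
\item If $\cL_\nu(\cC(G))\subseteq\Z_p$, then $\nu=\Det(x)\eps$ with $x\in\Z_p[G]^\times$ and $\eps^p=1$.
\end{enumerate}
\end{proposition}

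\begin{proof}
The kernel of reduction modulo $p$ on $R(G)$ is generated by the elements $\Ind(\psi-\psi')$ with $\psi\equiv\psi'$ linear \cite[Prop.~1.8]{De}. The reduction of $\nu$ is therefore an equivariant homomorphism on Brauer characters, and so is the reduction of a determinant. We may thus assume that $\nu$ takes values in principal units, and it then suffices to treat a power of $\nu$ with exponent prime to $p$. By Solomon's Induction Theorem and \eqref{res}, we may assume $G=C\rtimes P$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$.

The irreducible characters of $G$ are then the $\Ind_{CP_\chi}^G(\chi\phi)$, where $\chi$ is a character of $C$, $P_\chi$ is its stabiliser and $\phi$ is an irreducible character of $P_\chi$. The ring $\Z_p[G]$ is a product of matrix rings over twisted group rings. By \cite[Thm.~12.3]{Ol}, the determinants of the factor attached to $\chi$ map onto the invariant elements of $\Det(\cO[P_\chi]^\times)$, where $\cO=\Z_p[\chi]$. So an equivariant homomorphism on $R(G)$ is determinantal as soon as each of its $\chi$-components is. This proves (i).

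For (ii) we show that $\nu'=\nu_{CP_\chi,\chi}$ is uniquely of the form $\Det(x)\eps$, with $\eps^p=1$ and $\eps$ trivial on linear characters. By uniqueness, these $\eps$ then assemble to an equivariant homomorphism on $R(G)$, and we conclude as for (i).

We use two facts about a $p$-group $P$ \cite[Thms.~6.6 and 7.3]{Ol}. The integral logarithm maps $\Det(\cO[P]^\times)$ onto the kernel of the map $\sum a_gg\mapsto\prod g^{\mathrm{Tr}\,a_g}$ from the free $\cO$-module on the conjugacy classes to $P^\ab$. The torsion subgroup of $\Det(\cO[P]^\times)$ is $\mu_\cO\times P^\ab$. The second fact gives uniqueness.

The integral logarithm of $\nu'$ is $\sum_c\cL_{\nu_{CP_\chi}}(\chi1_c)\,c$, which has coefficients in $\cO$ by \eqref{res}. It lies in the above kernel, because this can be checked on $P_\chi^\ab$, where $\nu'$ is a determinant. Hence $\nu'=\Det(x)\eps$ with $\log\eps=0$, and we can arrange that $\eps$ is trivial on linear characters. By admissibility, for every subgroup $U$ of $P_\chi$ we have $\eps_{U^\ab}=\zeta_Ug_U$ with $\zeta_U\in\mu_\cO$ and $g_U\in U^\ab$.

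Let $V$ have index $p$ in $U$. Evaluation at $\Ind_V^U1$ gives $\zeta_V=\zeta_U^p$, so all $\zeta_V$ are trivial. Let $\rho$ be a linear character of $V$. Since $g_V$ is $U$-invariant, evaluation at $\Ind_V^U((\rho\circ\ver)|_V)$ gives $\rho(g_V)^p=\rho(\ver g_U)^p$. By induction $g_V^p=1$ for all $V$, and so $\eps^p=1$.
\end{proof}

\subsection{Wall's congruence}

Let $U$ be a finite group and $V$ an abelian normal subgroup with $U/V$ cyclic of order $p^n>1$. Let $V'/V$ be the subgroup of order $p$, and let $\ft=\tr_{U/V}\Z_p[V]$, an ideal of $\Z_p[V]^U$. By \textit{Wall's congruence} we mean
\begin{equation}\label{wall}
\nu_V\equiv\ver(\nu_{V'^{\ab}})\pmod\ft.
\end{equation}
For profinite groups it is to be read in all finite quotients. Claim (i) below is a case of the M\"obius-Wall congruence of \cite{RW3}, extended to matrices that need not be invertible.

\begin{lemma}\label{walllemma}\
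\begin{enumerate}
\item The determinants of any square matrix over $\Z_p[U]$ satisfy \eqref{wall}.
\item Let $U=C\times P$ with $C\subseteq V$ of order prime to $p$ and $P$ a $p$-group. Let $\chi$ be a character of $C$ and $e\in\Z_p[C]$ the idempotent of its Galois orbit. If \eqref{wall} holds after multiplication by $e$, then $\cL_{\nu_U}(\chi f)$ is integral for every $f\in\cC(P)$ supported on $V\cap P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume, by continuity, that the entries are sums of group elements. Regard the matrix as a directed graph with edges labelled in $U$. For a subgroup $H$, the determinant over $\Z_p[H^\ab]$ is a signed sum over the spanning families of disjoint cycles in the covering graph with fibre $H\backslash U$. Each family contributes the product of the monodromies of its cycles. For $H=V$ the group $U/V$ permutes the families, and the free orbits contribute to $\ft$. The other families are the preimages of those for $V'$. The preimage of a cycle with monodromy $h$ contributes $\ver(h)$, with the same sign as $p$ is odd. This proves (i).

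For (ii), write $f$ for $\chi f$ and work in $e\Z_p[V]$. Let $\Phi$ and $N$ be the ring endomorphisms induced by $v\mapsto v^p$ and $v\mapsto\prod_{\sigma\in V'/V}v^\sigma$. They agree on the image of $\ver$. We have
\[ f=p^{-n}\Ind_Vf,\qquad\Psi f=p^{1-n}\Ind_{V'}(f\circ\ver)+p^{-n}\Ind_V(f\circ\Phi-f\circ N).\]
Writing $\nu_V=(1+\tau)\ver(\nu_{V'^{\ab}})$ with $\tau\in\ft$, we obtain
\[p^{n+1}\cL_{\nu_U}(f)=f\Bigl(\log\frac{(1+\tau)^p(1+N\tau)}{1+\Phi\tau}\Bigr).\]
Now $\tau^p\equiv\Phi\tau-N\tau$ modulo $p\ft$. Indeed, both sides are $\Z_p$-linear in $\tau$ modulo $p\ft$, so we may take $\tau=\tr(v)$. Expand $\tau^p$ over $p$-tuples in $U/V$ modulo translation. The tuples fixed by rotation give $\tr(v^p)+(p-1)\tr(Nv)$, and the others give an element of $p\ft$.

As $N\tau\in p\Z_p[V]^U$, the displayed fraction lies in $1+p\ft$. Its logarithm lies in $p\ft$, on which $f$ is divisible by $p^{n+1}$.
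\end{proof}

\section{Conjugacy classes in Galois groups}

Let $\cA$ be a $\Z_p$-subalgebra of $\cC(G)$. An \textit{$\cA$-class} is a maximal subset of $G$ on which every element of $\cA$ is constant modulo $p$.

\begin{lemma}\label{glue}
Let $\mathcal M\subseteq\cC(G)$ be an $\cA$-submodule, $\Omega$ a closed union of $\cA$-classes and $f\in\cC(G)$. If $f$ agrees with an element of $\mathcal M$ on each $\cA$-class in $\Omega$, then it agrees with an element of $\mathcal M$ on $\Omega$.
\end{lemma}

\begin{proof}
For $a\in\cA$, the finite $\Z_p$-algebra $\Z_p[a]$ contains the idempotent $\lim_na^{(p-1)p^n}$. So each $\cA$-class is an intersection of open and closed sets whose characteristic functions lie in $\cA$. Now use compactness and a partition of unity.
\end{proof}

\subsection{Maximal $p$-extensions}

Let $G=G_K(p)$, and write $G_w\supseteq I_w$ for decomposition and inertia groups. A \textit{TI-coset} of an open subgroup $V$ is a coset $X$ in $V$ of an open subgroup containing $[V,V]$, such that $X\cap yXy^{-1}=\emptyset$ for all $y\notin V$. An element outside $V$ commutes with no element of $X$. Hence
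\begin{equation}\label{ti}
\Ind'_Vf=\Ind_Vf\quad\text{if $f$ is supported on $X$.}
\end{equation}
A non-empty intersection of TI-cosets of $V$ and $V'$ is a TI-coset of $V\cap V'$. The functions $\Ind_V1_X$ therefore span a subalgebra $\cA_0$ of $\cA(G)$.

\begin{theorem}\label{sep}
Each $\cA_0$-class is of one of the following types:
\begin{enumerate}
\item a single conjugacy class;
\item a set of conjugates of elements of $gI_w$, where $w$ is tame and $g\in G_w\setminus I_w$;
\item a subset of the union of the inertia groups at tame places.
\end{enumerate}
\end{theorem}

\begin{proof}
The cohomology of $G_F(p)$ with $p$-primary coefficients is that of $G_F$, and $G$ has strict cohomological dimension two by Tate's theorem \cite[Ch.~X]{NSW}. So $G$ is torsion-free. Moreover, if $U$ is closed in $G$ and $V$ has index $p$ in $U$, then the transfer maps $U^\ab$ onto $(V^\ab)^U$ \cite[(3.6.4)]{NSW}. We shall use the following observation.

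$(*)$ Let $U_0\supset\dots\supset U_r=V\ni g$ be a chain with steps of index $p$, such that $g$ is never $U_i$-invariant in $U_{i+1}^\ab$. Then no $y\in U_0\setminus V$ conjugates an element of $g[V,V]$ into $g[V,V]$.

Indeed, such a $y$ lies in some $U_i\setminus U_{i+1}$, and fixes $g$ in $U_{i+1}^\ab$. If the conclusion of $(*)$ holds for all $y\in G\setminus V$ then, by compactness, $g[V,V]$ is an intersection of TI-cosets.

\smallskip
\textit{Step 1: local elements.} Let $w$ be tame, $g\in G_w\setminus I_w$ and $V\supseteq G_w$. In a chain from $G$ to $V$ the place $w$ splits at each step. By the Grunwald-Wang Theorem, some character of $U_{i+1}$ is non-trivial on $g$ and trivial at the conjugate places. So $(*)$ applies. As $V$ shrinks to $G_w$, the coset $g[V,V]$ shrinks to $g[G_w,G_w]\subseteq gI_w$. The class of $g$ is thus of type (ii).

It remains to show that an element $g$ that lies in no tame decomposition group lies in arbitrarily small TI-cosets.

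\smallskip
\textit{Step 2: the centraliser $Z$ of $g$.} Some open subgroup $U\ni g$ of $Z$ has a character of order $p$ that is non-trivial on $g$. If $U\ne\overline{\langle g\rangle}$, then $g$ lies in a subgroup $V$ of index $p$ in $U$. It is then a transfer in $V^\ab$, and hence a $p$-th power in $U^\ab$, which is absurd. So $Z$ has an open central subgroup isomorphic to $\Z_p$. Its commutator subgroup is thus finite, hence trivial, and $Z\cong\Z_p$. Write $g=g_0^{p^{m-1}}$, where $g_0$ generates $Z$.

From now on all open subgroups contain $Z$. A \textit{detector} on $U=G_F(p)$ is a class $a\in H^1(F,\Z/p^m)$ such that $a(g_0)$ is a unit. Detectors exist if $U$ is small. Call a step $U\supset V$ of index $p$ \textit{good} if some detector $a$ on $U$ is the corestriction of a class $a'$ on $V$. In that case $g$ is not $U$-invariant in $V^\ab$, since otherwise $a(g)=a'(\ver g)=a'(g^p)=0$.

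\smallskip
\textit{Step 3: detectors that vanish locally.} We claim there are $U_0=G_{F_0}(p)$ and tame places $w_1\ne w_2$ of $F_0$ with the following property. For $i=1,2$ and any finite set of tame places not containing $w_i$, some detector on $U_0$ vanishes at all these places.

For small $U=G_F(p)$, consider the non-zero functional $\alpha\colon a\mapsto a(g_0)\bmod p$ on $H^1(F,\Z/p^m)$. If it does not factor through localisation at any finite set of tame places, then any $w_1,w_2$ will do. Otherwise, by the Grunwald-Wang Theorem, it is uniquely a finite sum of local functionals $\alpha_w$. If two of these are non-zero, we take their places.

Suppose that, for every small $U$, exactly one $\alpha_w$ is non-zero. These places are compatible as $U$ shrinks, so they lie below one place $w$ of $K(p)$. Since $Z\cap G_w\neq Z$, a given detector $a$ becomes divisible by $p$ on $Z\cap G_w$, and hence on $U\cap G_w$ for some $U$. Then $\alpha(a)=\alpha_w(a)=0$, a contradiction.

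\smallskip
\textit{Step 4: construction of good steps.} Let $U=G_F(p)\subseteq U_0$ and $i\in\{1,2\}$. Let $T$ be a finite set of finite places $w$ of $F$ with $\mu_p\subset F_w$, none above $w_i$. We construct a good step from $U$ in which no place of $T$ splits.

Choose two further tame places $t,t'$, not above $w_i$, whose Frobenius elements generate the Sylow $p$-subgroup of $\Gal(F(\mu_{p^m})/F)$. Choose a detector $a$ that vanishes at $t$, $t'$ and the tame places of $T$, and let $\bar a$ be its reduction modulo $p$. Let $\Sigma$ consist of $T$, $t$, $t'$, the $p$-adic places and the places at which $a$ ramifies. For $w\in\Sigma$ define $N_w\subseteq H^1(F_w,\F_p)$ as follows.
\begin{itemize}
\item If $w\in T\cup\{t,t'\}$ is tame, then $N_w$ is the whole space, of dimension two.
\item If $w\in T$ is $p$-adic, then $N_w$ is a plane orthogonal to $\bar a$ that does not contain the line cutting out the degree $p$ layer of $F_w(\mu_{p^\infty})$. It exists because the whole space has dimension $[F_w:\Q_p]+2\geq4$.
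\item Otherwise $N_w=0$.
\end{itemize}

Every element of $\bigoplus_wN_w$ comes from a class $c\in H^1(F,\F_p)$ that, outside $\Sigma$, ramifies only where $a$ vanishes. By Poitou-Tate duality, this requires orthogonality to the classes in $H^1(F,\mu_p)$ that vanish at all these places. By Chebotarev's Theorem such a class dies in the field cut out by $a$. It is therefore zero or, if $\mu_p\subset F$, a multiple of $\bar a$, and so is orthogonal to every $N_w$.

The condition $c(g_0)=0$ restricts the local components to a subspace of codimension at most one. We can thus impose it and still have $c_w\neq0$ for all $w\in T$, with $c$ ramified at one of $t,t'$, say $t$. Let $F'$ be the field cut out by $c$, and let $I$ be the augmentation ideal of $(\Z/p^m)[\Gal(F'/F)]$. The obstruction to $a$ being a corestriction from $F'$ lies in $H^2(F,I)$.

This obstruction vanishes locally. That is clear where $a$ or $c$ vanishes, and where both are unramified. At a $p$-adic place $w\in T$, the extension adds no $p$-power roots of unity. The kernel of restriction on $H^1(F_w,\mu_{p^m})$ is then the image of $c_w\otimes\mu_p$. As $a$ is orthogonal to this, it is a local corestriction by duality.

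The group of locally trivial classes in $H^2(F,I)$ is dual to that in $H^1(F,\Hom(I,\mu_{p^m}))$. The latter classes are inflated from $\Gal(F'(\mu_{p^m})/F)$, whose Sylow $p$-subgroup is the decomposition group at $t$, and so they vanish. The step $F'/F$ is therefore good.

\smallskip
\textit{Step 5: conclusion.} A local extension of degree $p$ kills $H^2(F_w,\F_p)$. By the Hasse principle, two applications of Step 4 (with $i=1$ and $i=2$) kill any given class in $H^2(F,\F_p)$. By d\'evissage, a chain of good steps kills any given class in $H^2(U,I)$, for any finite $p$-primary $U$-module $I$.

Given any step $U\supset V$ inside $U_0$, apply this to the obstruction for a detector to be a corestriction from $V$. We reach a subgroup $U'$ such that either $U'\subseteq V$ or the step $U'\supset U'\cap V$ is good. Hence chains of good steps lead from $U_0$ to arbitrarily small open subgroups $V\supseteq Z$.

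As $V$ shrinks to $Z$, the coset $g[V,V]$ shrinks to $g$. By compactness, for small $V$ any $y$ that conjugates an element of this coset into it lies in $U_0$. Then $(*)$ shows that $y\in V$, as required.
\end{proof}

\subsection{The absolute Galois group}

Let $\cZ\subset G_\Q$ be the union of all decomposition groups $G_\ell$ at finite primes $\ell\ne p$. Distinct decomposition groups meet trivially \cite[(12.1.3)]{NSW}, so each contains the centralisers of its non-trivial elements. We write $g=g_pg_{p'}$ for the decomposition of $g$ into its $p$-part and its prime-to-$p$ part.

\begin{proposition}\label{sepQ}
An $\cA(G_\Q)$-class that is not a single conjugacy class is contained in $\cZ$.
\end{proposition}

\begin{proof}
Let $g,h$ be non-conjugate elements of one class. By Brauer's Theorem all characters take congruent values on them, so $g_{p'}$ and $h_{p'}$ are conjugate. If $g_p=1$, then $h_p\ne1$ and $g$ is conjugate into $\overline{\langle h\rangle}$. So we may assume $g_p\ne1$. Fix a finite quotient $G_0$ in which $g_p\neq1$ and $g,h$ are not conjugate. Let $S$ be the set of primes $\ell\ne p$ that ramify in $G_0$.

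Let $G_1$ be any larger finite quotient, $s$ the image of $g_{p'}$, and $P$ a Sylow $p$-subgroup of its centraliser. Let $H\subseteq G_\Q$ be the preimage of $\langle s\rangle\times P$. Consider the conjugates $y^{-1}gy$, for $y\in G_\Q/H$, that map to $sP$. Their number is prime to $p$. For $a\in\cA_0\subseteq\cC(H(p))$, the function $\Ind_H(1_{sP}\,a)$ lies in $\cA(G_\Q)$ and so takes congruent values at $g$ and $h$. Taking $a$ to be a suitable idempotent, we find conjugates $g',h'$ of $g,h$ that map to $sP$ and whose images in $H(p)$ lie in one $\cA_0$-class.

Their images under $H(p)\to P\to G_0$ are not conjugate under $P$, and that of $g'$ is non-trivial. By Theorem \ref{sep}, the image of $g'$ in $H(p)$ thus lies in a tame decomposition group whose inertia group has non-trivial image in $G_0$. Hence the image of $g_p$ in $G_1$ lies in a decomposition group at a prime of $S$. By compactness the same holds in $G_\Q$. As $g$ centralises $g_p$, it lies in that decomposition group.
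\end{proof}

\section{Totally real fields}

From now until \S\ref{prs} we assume Hypothesis \ref{hyp}\,(i), so that $\lambda$ is admissible. In this section $K$ is totally real. We call a linear character $\chi$ of $G_K$ \textit{generic} if it is totally odd, has order prime to $p$, and ramifies at every $p$-adic place and at some tame place. Such characters exist, and remain generic over $p$-extensions. Fix one, with field $K_\chi$ and idempotent $e\in\Z_p[\Gal(K_\chi/K)]$.

\begin{proposition}\label{cong}
Let $K'/K$ be cyclic of degree $p^n>1$, with $n=1$ or $K'\subset K\Q_\infty$. Let $L/K$ be a finite Galois $p$-extension that is abelian over $K'$. Then $\lambda$ satisfies \eqref{wall}, after multiplication by $e$, for $U=\Gal(LK_\chi/K)$ and $V=\Gal(LK_\chi/K')$.
\end{proposition}

\begin{proof}
\textit{Step 1: Stickelberger elements.} Let $K''$ be the subfield of index $p$ in $K'$, and let $S$ contain the $p$-adic places and those ramified in $LK_\chi$. Let $\zeta'$ and $\zeta''$ be the $S$-truncated Deligne-Ribet pseudomeasures of $K'$ and $K''$ \cite{DR}. For a cyclic extension, the theorem of Ritter and Weiss \cite{RW2} states the following. There is an element of $G_K$ whose transfers $g',g''$ to $K',K''$ have non-trivial images in $\Gamma$ and satisfy
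\[2^{-[K':\Q]}(1-g')\zeta'\equiv2^{-[K'':\Q]}\ver((1-g'')\zeta'')\]
modulo traces from $K'$ to $K$. This congruence takes place in the Iwasawa algebra of the maximal totally real abelian extension of $K'$ unramified outside $S$.

The two powers of $2$ are congruent modulo $p^n$, and $p^n$ times an invariant element is a trace. Let $\kappa$ be the cyclotomic character, and apply the map $h\mapsto\kappa(h)h^{-1}$, which carries even parts to odd parts. Our assumption on $K'$ gives $\kappa^p\equiv\kappa\bmod p^n$ on $G_{K''}$, so this map commutes with $\ver$ modulo $p^n$. It takes $\zeta',\zeta''$ to the Stickelberger elements $\theta',\theta''$ at $s=0$, whose $e$-components are integral because $\chi\ne\omega$. Thus $(1-\kappa(g')g'^{-1})\,e(\theta'-\ver\theta'')$ is a trace.

The first factor can be cancelled. Indeed, a power $\gamma$ of $g'$ generates a copy of $\Z_p$ that is fixed by $\Gal(K'/K)$ and injects into $\Gamma$. The module of invariants modulo traces therefore has the form $B[[\gamma-1]]$ with $p^nB=0$, and $\gamma-\kappa(\gamma)$ acts injectively on it. So the $e$-components of the Stickelberger elements satisfy \eqref{wall}.

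As $\chi\ne\omega$, the complex $eC_{LK_\chi,S}$ is represented by a square matrix over $e\Z_p[U]$. Let $a'$ and $a''$ be its determinants for $K'$ and $K''$. By the definition of $\lambda$ we can choose the bases so that $e\theta'=\lambda_Va'$ and $e\theta''=\lambda_{V'^{\ab}}a''$. Lemma \ref{walllemma}\,(i) now gives
\begin{equation}\label{times}
\bigl(\lambda_V-\ver\lambda_{V'^{\ab}}\bigr)\,a'\in e\ft.
\end{equation}

\textit{Step 2: an auxiliary extension.} Let $k=\F_p(\chi)$ and $\overline T=k(\chi^{-1})(1)$. Let $S_0$ consist of the finite places ramified in $LK_\chi$. For each $N$ we construct a surjection $\delta\colon G_K\to\Delta=\Z/p^N$, unramified outside a set $S\supseteq S_0$, such that
\begin{equation}\label{bock}
\cup\,\delta\colon H^1(\cO_{K,S},\overline T)\to H^2(\cO_{K,S},\overline T)
\end{equation}
is injective, and the dimension $d$ of its source is bounded independently of $N$. We use the method of Mazur and Rubin \cite{MR} for lowering Selmer ranks.

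Let $\delta_w$ be unramified and surjective for tame $w\in S_0$, and zero for $w\mid p$. Consider the Selmer group of $\overline T$ defined by $x_w\cup\delta_w=0$ on $S_0$ and by the unramified condition elsewhere. At a tame place the local condition has dimension $\dim H^0(K_w,\overline T)$. At a $p$-adic place it exceeds this by $[K_w:\Q_p]$, and at a real place it is smaller by one. By the Greenberg-Wiles formula, the Selmer group and its dual have the same dimension.

Suppose they contain non-zero classes $x$ and $x^*$. As $\chi\notin\{1,\omega\}$, both remain non-zero over $K_\chi(\mu_{p^N})$. So there is a place $q$, split in this field, at which both are non-zero. Let $\delta_q$ be totally ramified of order $p^N$, and replace the condition at $q$ by $x_q\cup\delta_q=0$. This line differs from the unramified line. A class in the new Selmer group is orthogonal to $x_q^*$ by reciprocity, so it is unramified at $q$, and hence trivial there. The dimension therefore drops, and the two Selmer groups still have equal dimension. After adding a set $Q$ of boundedly many such places, the Selmer group is zero.

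By Lemma \ref{gw}, the $\delta_w$ for $w\in S_0\cup Q$ come from a global $\delta$ that otherwise ramifies only where $\chi$ is unramified and non-trivial. At such places every class in $H^1(K_w,\overline T)$ is unramified. So \eqref{bock} is injective, even after localisation at $S_0\cup Q$, and $d\leq|S_0\cup Q|$.

\smallskip
\textit{Step 3: cancellation.} The ring $B=(e\Z_p[V])^U/e\ft$ is finite and local, with residue field $k$. Apply \eqref{times} to the compositum of $L$ and the field cut out by $\delta$. We obtain an equation $ya=0$ in $B[\Delta]$, where the augmentation of $y$ is the class of $\lambda_V-\ver\lambda_{V'^{\ab}}$.

Let $1+t$ generate $\Delta$. The complex $\mathrm R\Gamma(\cO_{K,S},\overline T\otimes k[\Delta])$ is represented by a square matrix whose Bockstein map is, up to sign, the bijection \eqref{bock}. Its determinant thus has $t$-adic order $d$. Since $k[\Gal(K'/K)]$ is a successive extension of $p^n$ trivial modules, the image of $a$ in $k[\Delta]$ has order $p^nd$ for large $N$.

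For any $j$, the ring $B[\Delta]$ maps onto $B[t]/t^j$ once $N$ is large. Filtering $B$ by a composition series shows that $y$ vanishes modulo $t^{j-p^nd\cdot\mathrm{length}(B)}$. As $d$ is bounded, the augmentation of $y$ is zero.
\end{proof}

\begin{proposition}\label{real}
For every $f\in\cC(G_K(p))$, the value $\cL_{\lambda_K}(\chi f)$ is integral.
\end{proposition}

\begin{proof}
Let $V_n\subseteq G=G_K(p)$ correspond to the $n$-th layer of $K\Q_\infty$. Call a class function \textit{cyclic} if, for some $n\ge0$, it is supported on $V_n$ and factors there through $V_n^\ab$. By Proposition \ref{cong} and Lemmas \ref{ind}\,(i) and \ref{walllemma}\,(ii), the assertion holds for cyclic functions, over $K$ and over all its $p$-extensions. If $f$ is cyclic and $X$ is a TI-coset of $V$, then $f1_X$ is cyclic on $V$, and $\chi f\Ind_V1_X=\Ind'_V(\chi f1_X)$ as in \eqref{ti}. By \eqref{res}, the assertion holds on the $\cA_0$-module generated by cyclic functions.

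By Lemma \ref{glue} it remains to show that any $f$ agrees with a cyclic function on a given $\cA_0$-class $E$. We use the types of Theorem \ref{sep}, of which type (i) is trivial. By the Grunwald-Wang Theorem, the groups $(V_n\cap G_w)^\ab$ inject into $V_n^\ab$, and their images for distinct places of the $n$-th layer meet trivially.

In type (ii), choose $n$ with $V_n\cap G_w=\overline{\langle g\rangle}I_w$. As $I_w$ is abelian, elements of $gI_w$ with the same image in the abelianisation of this group are conjugate. So the map from $E$ to the space of $G$-orbits in $V_n^\ab$ separates conjugacy classes, and $f|_E$ extends to a cyclic function.

In type (iii), $E$ lies in every $V_n$, and the commutator subgroups of the groups $V_n\cap G_w$ shrink to $1$. So the maps from $E$ to the orbit spaces of the $V_n^\ab$ jointly separate conjugacy classes. By compactness $f|_E$ factors through one of them.
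\end{proof}

\section{The proof of Theorem \ref{main}}

Let $q\neq p$ be a prime with $q\equiv1\bmod4$. Let $G^+$ be the Galois group of the maximal extension of $\Q$ in which $\infty$, $p$ and $q$ split completely, and set $\chi_0=\omega\cdot(\frac{\cdot}{q})$. If $\chi$ is a linear character of order prime to $p$ of an open subgroup of $G^+$, then $\chi_0\chi$ is generic. Let $\cZ'\subset\cZ$ be the union of the decomposition groups at primes other than $p$ and $q$.

Given a number field with finitely many linear characters, and finitely many primes $\ell\neq p,q$, one can find such data inside $G^+$ with the same completions and local characters above each $\ell$. This follows from weak approximation, Krasner's Lemma and the Grunwald-Wang Theorem. By Mackey's formula, $\cA(G^+)$ and $\cA(G_\Q)$ thus have the same restrictions to $G_\ell\cup G_{\ell'}$. We deduce:

$(**)$ Elements of $\cZ'$ in the same $\cA(G^+)$-class lie in the same $\cA(G_\Q)$-class. Elements of $\cZ'$ that are conjugate in $G^+$ are conjugate in $G_\Q$.

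\subsection{Integrality of the logarithm}\label{logstep}

\begin{proposition}\label{logint}
One has $\cL_\lambda(\cC(G_\Q))\subseteq\Z_p$.
\end{proposition}

\begin{proof}
Let $f\in\cC(G_\Q)$, and choose $q$ to split completely in a Galois extension through which $f$ factors. Multiplication by $\chi_0$ commutes with $\Ind'$, because $\chi_0^p=\chi_0$. By Lemma \ref{ind} and Proposition \ref{real}, $\cL_\lambda$ is therefore integral on the $\cA(G^+)$-module
\[\mathcal M=\cA(G_\Q)+\chi_0\,\cC(G^+).\]
By Lemma \ref{glue} it suffices to match $f$ with an element of $\mathcal M$ on each $\cA(G^+)$-class $\Omega\subseteq G_\Q$.

If $\Omega$ meets $\cZ'$, then by $(**)$ the intersection lies in one $\cA(G_\Q)$-class $E$, and $E\subseteq\cZ$ by Proposition \ref{sepQ}. By $(**)$ and the choice of $q$, the function $f|_\cZ$ only depends on conjugacy classes in $G^+$. As $E$ is compact and $\chi_0$ is constant on it, some $b\in\chi_0\cC(G^+)$ agrees with $f$ on $E$. If $\Omega$ does not meet $\cZ'$, set $b=0$.

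Every other $\cA(G_\Q)$-class in $\Omega$ is a single conjugacy class or consists of elements of decomposition groups at $q$. On either kind, $f$ and $b$ are constant. By Lemma \ref{glue}, $f-b$ agrees on $\Omega$ with an element of $\cA(G_\Q)$.
\end{proof}

\subsection{Transfer defects}\label{defects}

By Propositions \ref{det}\,(ii) and \ref{logint} and compactness, $\lambda$ is the product of a determinantal homomorphism and an admissible homomorphism $\eps\colon R(G_\Q)\to\mu_p$. Let $\chi$ be a linear character of $G_K$ of order prime to $p$. By the description of torsion units used in Proposition \ref{det}, there is an element $g_{K,\chi}\in G_K(p)^\ab$ of order dividing $p$ such that $\eps_K(\chi\psi)=\psi(g_{K,\chi})$ for all linear characters $\psi$ of $G_K(p)$. For a cyclic extension $K'/K$ of degree $p$ we define the \textit{transfer defect}
\[d(K'/K,\chi)=g_{K',\chi}\cdot\ver(g_{K,\chi})^{-1}.\]
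The coefficient of an invariant group element in a trace is divisible by $p$. So the defect is trivial if and only if the $\chi$-component of $\eps$ satisfies \eqref{wall}. If it is trivial for all steps in $K(p)/K$, then
\begin{equation}\label{detform}
\eps_K(\chi\phi)=(\det\phi)(g_{K,\chi})\quad\text{for all }\phi\in R(G_K(p)),
\end{equation}
since $\det\Ind\psi=\psi\circ\ver$ in groups of odd order. By Proposition \ref{cong} and Lemma \ref{walllemma}\,(i), this is the case if $K$ is totally real and $\chi$ is generic.

\begin{lemma}\label{free}
Let $s\in G_\Q\setminus\cZ$ have order prime to $p$. Then $H^2(Z,\F_p)=0$ for every open subgroup $Z$ of the centraliser of $s$.
\end{lemma}

\begin{proof}
Otherwise the Hasse principle gives a decomposition group $D$ at a finite prime with $H^2(Z\cap D,\F_p)\ne0$. Then $p^\infty$ does not divide $[D:Z\cap D]$. In particular $s$ centralises a non-trivial element of $D$, so $s\in D$, and $D$ lies above $p$. Moreover, $s$ centralises an open subgroup of the wild inertia group. This group is free pro-$p$, so roots in it are unique, and $s$ centralises all of it. By local class field theory, $s$ then acts trivially on the principal units of every finite tame Galois extension of $\Q_p$. So $s$ lies in the wild inertia group, and $s=1\in\cZ$, a contradiction.
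\end{proof}

\begin{proposition}\label{indep}
The defect $d(K'/K,\chi)$ is independent of $\chi$. In particular, it is trivial if $K$ is totally real.
\end{proposition}

\begin{proof}
Let $\cO$ be the ring of integers of $\Q_p^{\mathrm{ur}}$. We regard $\cO\otimes R(G_\Q)$ as a ring of class functions, and extend $\eps$ to an $\cO$-linear map to $\overline\F_p\otimes\mu_p$, written additively. Call an element of order prime to $p$ \textit{$p$-regular}. For an open and closed invariant set $Y$ of $p$-regular elements, set $e_Y(g)=1_Y(g_{p'})$.

In a finite quotient, let $s$ be $p$-regular and $P$ a Sylow $p$-subgroup of its centraliser. The function $\Ind_{\langle s\rangle\times P}1_{sP}$ takes unit values where $g_{p'}$ is conjugate to $s$, and vanishes elsewhere. The idempotent of the class of $s$ is therefore a polynomial in it without constant term. By Mackey's formula, every $e_Y$ is thus an $\cO$-linear combination of characters $\Ind_H\chi'$, with $\chi'$ linear of order prime to $p$. If $H_0$ is an open subgroup containing the centraliser of $s$, and $Y$ lies in a small enough neighbourhood of the class of $s$, then we can take all $H\subseteq H_0$.

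Call $x\in\cO\otimes R(G_\Q)$ \textit{negligible at $s$} if $\eps(e_Yx)=0$ for all $Y$ inside some neighbourhood of the class of $s$. This holds in two cases.
\begin{itemize}
\item It holds if $x(g)=0$ whenever $g_{p'}=s$, since then $e_Yx=0$.
\item It holds for every $x$ if $s\notin\cZ$. Indeed, we may take $x=\Ind(\chi\psi)$ with $\psi$ of $p$-power order. By Lemma \ref{free}, each conjugate of $\psi$ becomes a $p$-th power on intersecting its domain with a suitable $H_0$. Then $e_Yx$ is a combination of characters $\Ind(\chi'\psi'^p)$, and $\eps$ kills these.
\end{itemize}

Now let $\psi$ be a linear character of $G_{K'}(p)$, and set
\[\phi=\Ind_{G_{K'}}^{G_K}(\psi-1)-(\psi\circ\ver-1),\qquad x=\Ind_{G_K}^{G_\Q}\bigl((\chi-1)\phi\bigr).\]
Then $\eps(x)$ is the value of $\psi$ at $d(K'/K,\chi)/d(K'/K,1)$, and we must show that it vanishes. Choose $q$ to split completely in a Galois extension through which $x$ factors. Then $x$ vanishes on $p$-elements and on $G_q$, so it is negligible at every $s\notin\cZ'\setminus\{1\}$.

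By compactness, it suffices to show that each $p$-regular class $y$ of $G^+$ has a neighbourhood such that $\eps(e_Yx)=0$ for all $Y$ pulled back from inside it. This is clear if $x$ is negligible at all points above $y$. Otherwise, by $(**)$, there is exactly one $p$-regular class of $\cZ$ above $y$, say that of $s\in G_\ell\setminus\{1\}$ with $\ell\neq p,q$.

Choose data $(K,K',\chi,\psi)$ inside $G^+$ with the same behaviour above $\ell$, and let $x^+\in R(G^+)$ be the resulting character. It agrees with $x$ on $G_\ell$, which contains the centraliser of $s$. Hence $x-\chi_0(s)^{-1}\chi_0x^+$ is negligible at all points above $y$.

Finally, for $Y$ pulled back from $G^+$, the element $e_Y\chi_0x^+$ is a combination of characters $\Ind_{G_F}(\chi'\phi')$. Here $F$ is totally real, $\chi'$ is generic, and $\phi'\in R(G_F(p))$ has trivial determinant, because $\phi$ has. By \eqref{detform}, $\eps$ kills these characters. This completes the proof.
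\end{proof}

\subsection{The functional equation}\label{fe}

We now also assume Hypothesis \ref{hyp}\,(ii), and return to multiplicative notation. Define
\[\eps'(\phi)=\bigl(\eps(\phi)/\eps(\phi^\vee\omega)\bigr)^2.\]
Call a homomorphism \textit{local} if it is trivial on every $\phi$ whose restriction to $G_{\Q_p}$ is zero.

We use the following consequence of the functional equation. Let $L/\Q$ be finite Galois. Let $\lambda_0$ and $\lambda_1$ be the ratios of the zeta elements of $h^0(L)$ and $h^0(L)(1)$ to integral trivialisations. Then
\begin{equation}\label{loc}
\phi\mapsto\bigl(\lambda_0(\phi)/\lambda_1(\phi^\vee)\bigr)^2\quad\text{is local, up to a determinantal factor.}
\end{equation}
Indeed, by \cite[Thm.~5.3]{BF} the quotient represents the $p$-part of the epsilon constant class studied in \cite{BlB}. By \cite[Thm.~4.1]{Br}, this $p$-part is induced from a decomposition group at $p$. We square only to be able to ignore signs, and do not assume that the epsilon constant class vanishes.

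\begin{lemma}\label{local}
There is an $x\in\Z_p[[G_\Q]]^\times$ such that $\eps'/\Det(x)$ is local.
\end{lemma}

\begin{proof}
Let $L/\Q$ be finite Galois with $\mu_p\subset L$, and set $\mathcal G=\Gal(L\Q_\infty/\Q)$. By compactness there is a trivialisation $b$ over $\Z_p[[\mathcal G]]$ with $\lambda_b=\eps$. Twisting $b$ by the cyclotomic character $\kappa$ gives trivialisations for $h^0(1)$ over all layers. Let $\lambda_1$ be the resulting homomorphism on $R(\mathcal G)$.

Let $F\subseteq L$ and $A=\Gal(L\Q_\infty/F)^\ab$. The basis $\fz$ of the main conjecture for $A$ is $\eps_A$ times the basis induced by $b$. By \eqref{ss}, for every character $\psi$ of $A$ at which $h^0(F)(1)$ is regular we have
\[\lambda_1(\Ind\psi)=(\psi\kappa)(\eps_A)=\eps(\Ind(\psi\omega)).\]
The second equality holds because the $g_{F,\chi}$ are torsion, and so have trivial image in $\Gamma$. For the same reason $\eps(\phi\rho)=\eps(\phi)$ for all $\rho$.

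The Iwasawa cohomology $H^2$ of a cyclotomic tower is a torsion module, so regularity holds at $\psi\rho$ for almost all $\rho$. By Brauer's Theorem, each $\phi\in R(\Gal(L/\Q))$ therefore satisfies $\lambda_1(\phi\rho)=\eps(\phi\omega)$ for almost all $\rho$.

By \eqref{loc} and compactness there is an $x\in\Z_p[[\mathcal G]]^\times$ with the following property. If $\phi$ restricts to zero on $G_{\Q_p}$, then for all $\rho$
\[\Det(x)(\phi\rho)=\bigl(\eps(\phi\rho)/\lambda_1(\phi^\vee\rho^{-1})\bigr)^2.\]
The right-hand side equals $\eps'(\phi)$ for almost all $\rho$. The left-hand side is given by a power series, which is therefore constant. So $\Det(x)(\phi)=\eps'(\phi)$. We conclude by compactness as $L$ grows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,(i)]
Set $\nu=\eps'/\Det(x)$, with $x$ as in Lemma \ref{local}. Write $\nu[K]$ for the unit it defines in $\Z_p[[G_K(p)^\ab]]$. The corresponding unit for $\eps'$ is the group element $(g_{K,1}g_{K,\omega})^2$. Let $K'/K$ be cyclic of degree $p$. By Lemma \ref{walllemma}\,(i),
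\begin{equation}\label{equiv}
\nu[K']\equiv\ver\nu[K]\bmod\ft\iff d(K'/K,1)\,d(K'/K,\omega)=1.
\end{equation}
By Proposition \ref{indep}, these conditions hold if $K$ is totally real. We use the fact that $\nu$ is local to extend them to all $K$.

Let $E/\Q_p$ be finite, and choose a totally real field $F$ with $F\otimes\Q_p=E$. By the Grunwald-Wang Theorem, $G_E(p)^\ab$ embeds in $G_F(p)^\ab$. Since $\nu$ is local, the value of a character on $\nu[F]$ only depends on its restriction to this subgroup. So $\nu[F]$ comes from a unit $\nu[E]$ of $\Z_p[[G_E(p)^\ab]]$, which is independent of $F$. Any cyclic extension $E'/E$ of degree $p$ is the completion of such an extension of $F$. Comparing the coefficients of invariant group elements, we obtain $\nu[E']\equiv\ver\nu[E]$ modulo traces.

For any number field $K$, locality and Mackey's formula give $\nu[K]=\prod_{w\mid p}\nu[K_w]$. If $w$ does not split in $K'$, we have just proved the congruence for its factor. If $w$ splits, its factor in $\nu[K']$ is the product of the $p$ conjugates of $\nu[K_w]$. Expanding this product shows that it is congruent to $\ver\nu[K_w]$. Hence the conditions in \eqref{equiv} hold for every $K'/K$.

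Proposition \ref{indep} now gives $d(K'/K,\chi)^2=1$ for every $\chi$. As $p$ is odd, all transfer defects are trivial. So \eqref{detform} holds for all $K$ and $\chi$. By Proposition \ref{det}\,(i), $\eps$ is determinantal, and hence so is $\lambda$.
\end{proof}

\subsection{Rank-one motives and CM abelian varieties}

\begin{proof}[Proof of Theorem \ref{main}\,(ii)]
We follow the twisting principle of \cite{HK} and \cite{FK}. Let $L_\infty$ be the compositum of $L\Q_\infty$ and the field cut out by $\chi_T$, and set $\Lambda=\Z_p[[\Gal(L_\infty/K)]]$. By claim (i) and compactness, there is a trivialisation $b$ over $\Lambda$ with $\lambda_b=1$. For each intermediate field $F$ of $L/K$, it induces the basis $\fz$ of the main conjecture for $\Gal(L_\infty/F)^\ab$.

Base change along the homomorphism $\Lambda\to\cR_p[G]$, $\sigma\mapsto\chi_T(\sigma)\sigma|_L$, gives a trivialisation $b_T$ of the determinant for $(M_L,\cR_p[G])$. Let $\xi$ be the ratio of the zeta element of $M_L$ to $b_T$, regarded as a homomorphism $R(G)\to(\C_p\otimes R)^\times$.

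Let $\psi$ be a linear character of $\Gal(L/F)$. By the functoriality of zeta elements \cite{BF}, $\xi(\Ind\psi)$ is the ratio of the zeta element of $M_F\otimes\psi$ to the corresponding twist of $\fz$. This motive is regular because $M_L$ is, so $\xi(\Ind\psi)=1$ by \eqref{ss}. Brauer's Theorem gives $\xi=1$, which proves the eTNC.
\end{proof}

Let $A$ be an abelian variety over a CM field $K$ with complex multiplication by $K$, as in \cite[\S5.2]{BBS}, and set $\cO_p=\Z_p\otimes\cO_K$. By the \textit{reciprocity law} we mean the formula in \cite[Prop.~5.8]{BBS}, which expresses the dual exponential of the Soul\'e-Stark element in terms of a Hecke $L$-value. The following result strengthens \cite[Thm.~5.10]{BBS}. It has no hypothesis on torsion points, Tate-Shafarevich groups or $\mu$-invariants, and does not omit the characters that fail \cite[Hyp.~4.1]{BBS}.

\begin{corollary}\label{cm}
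Let $L/K$ be a finite Galois extension with group $G$.
\begin{enumerate}
\item Let $G$ be abelian, and assume the Rubin-Stark Conjecture for all abelian extensions of $K$. Let $e\in K[G]$ be an idempotent on whose components the $L$-value is non-zero and the reciprocity law holds. Then the eTNC holds for $(h^1(A/L)(1),\cO_p[G]e)$.
\item Assume Hypothesis \ref{hyp} and that $L(A/L,1)\neq0$. Assume the reciprocity law for $A/F$ and the linear characters of $\Gal(L/F)$, for all $K\subseteq F\subseteq L$. Then the eTNC holds for $(h^1(A/L)(1),\cO_p[G])$.
\end{enumerate}
\end{corollary}

\begin{proof}
On a component with non-zero $L$-value, the reciprocity law shows that the Soul\'e-Stark element has non-zero dual exponential. The component is therefore regular, and the dual exponential is injective on its $H^1$. So its Bloch-Kato Selmer group vanishes, and the proof of \cite[Prop.~5.8]{BBS} shows that the reciprocity law is equivalent to \eqref{ss}. Claim (i) now follows from Corollary \ref{imc}. In claim (ii), all the $L$-values concerned are non-zero by the Aramata-Brauer Theorem, and so Theorem \ref{main}\,(ii) applies.
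\end{proof}

\section{The Perrin-Riou-Stark Conjecture}\label{prs}

No conjecture is assumed in this section. Let $K$ be a CM field of degree $2g$. Let $\chi\neq\omega$ be a character of $G_K$ of order prime to $p$ that is non-trivial at every $p$-adic place, and let $L$ be its field. Let $L_\infty$ be the compositum of $L$ with all $\Z_p$-extensions of $K$, and $U_{L_\infty,\chi}$ the $\chi$-part of the inverse limit of the $S$-units, where $S$ consists of the archimedean, $p$-adic and ramified places.

The conjecture of B\"uy\"ukboduk and Lei (\cite[Conj.~4.14]{BL}, \cite[Conj.~5.3]{BBS}) asserts that the Rubin-Stark elements $\eta^\chi_{F/K,S}$ of the finite layers of $L_\infty$ are the images of one element $u_1\wedge\dots\wedge u_g$, with all $u_i\in U_{L_\infty,\chi}$.

\begin{theorem}\label{counter}
For infinitely many $p$ there are an abelian CM field $K$ of degree $4p$, in which $p$ splits completely, and a quadratic character $\chi$ as above, such that $\eta^\chi_{L/K,S}$ is not in the image of $\bigwedge^gU_{L_\infty,\chi}$. In particular, the Perrin-Riou-Stark Conjecture is false.
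\end{theorem}

The proof uses the link between freeness and projective dimension noted in \cite[Prop.~5.5]{BBS}. It constructs a small non-zero Iwasawa module from auxiliary ramified primes, in the spirit of Ozaki \cite{Oz}.

\begin{proof}
\textit{Step 1: the fields.} Let $k=\Q(\mu_8)$. Choose a quadratic character $\chi$ of $G_k$ whose four conjugates over $\Q$ are independent, and let $k'$ be its field. By Chebotarev's Theorem, infinitely many primes $p>3$ split completely in $k$, satisfy $\chi(\mathfrak p)=-1$ for all $\mathfrak p\mid p$, and do not divide the class number of $k'$. Fix one. Let $k_\infty=\bigcup k_n$ be the $\Z_p^3$-extension of $k$, with group $\mathcal G$ and Iwasawa algebra $\Lambda$. The group $E=(\Z_p\otimes\cO_{k'}^\times)_\chi$ is free of rank two.

Choose primes $\mathfrak q_1,\mathfrak q_2,\mathfrak q_3$ of $k$ of degree one, above distinct primes $q_i\equiv1\bmod p$, such that:
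\begin{itemize}
\item $\chi(\mathfrak q_i)=1$, while $\chi=-1$ at the other primes above $q_i$;
\item the Frobenius elements of the $\mathfrak q_i$ generate $\mathcal G$;
\item the three reduction maps $E\to\F_{q_i}^\times/p$ at primes above the $\mathfrak q_i$ are pairwise independent;
\item $p$ is a $p$-th power modulo each $q_i$.
\end{itemize}
This is possible by Chebotarev's Theorem. Indeed, the last three conditions concern elementary abelian $p$-extensions on whose Galois groups $G_k$ acts by the distinct characters $1$, $\omega\chi$ and $\omega$.

Let $F\subset\Q(\mu_{q_1q_2q_3})$ be cyclic of degree $p$ and ramified at each $q_i$, and set $C=\Gal(F/\Q)$. We take $K=kF$, so that $L=k'F$.

\smallskip
\textit{Step 2: the Iwasawa module.} Set $A_n=\Cl(Lk_n)_\chi$ and $X=\varprojlim A_n$, where $\Cl$ denotes the $p$-part of the class group. As in the proof of \cite[Prop.~5.5\,(ii)]{BBS}, the groups $\Cl(k'k_n)_\chi$ vanish, and the $\chi$-parts $E_n$ of the units of $k'k_n$ map onto $E$ under the norm. Genus theory for $Lk_n/k'k_n$ gives
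\[(A_n)_C\cong\operatorname{coker}\Bigl(E_n\to\bigoplus_{i=1}^3\F_p[\Gal(k_n/k)/D_i]\Bigr),\]
where $D_i$ is the decomposition group of $\mathfrak q_i$ and the map is given by norm residue symbols.

By Nakayama's Lemma, $E_n$ maps onto the sum of any two of the three summands. The cokernel is thus a quotient of each summand. It is therefore cyclic and fixed by every $D_i$, and so has order at most $p$. For $n=0$ it has order $p$. Since $X$ surjects onto $A_0$, it is a non-zero cyclic $\Z_p[C]$-module. As a $\Lambda$-module it has dimension at most one, whereas $\Lambda$ has dimension four. So $\Fitt^0_\Lambda(X)$ has height at least three and, by the Auslander-Buchsbaum formula, $X$ has projective dimension at least three.

\smallskip
\textit{Step 3: exterior products.} Let $U$ be the $\chi$-part of the inverse limit of the units of the fields $Lk_n$. As in \cite[\S4.2]{BBS}, there is an exact sequence
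\[0\to U\to\Lambda^{m+g}\to\Lambda^m\to X\to0,\]
whose middle map specialises to the analogous map for $L$. Let $z\in\bigwedge^g\Lambda^{m+g}$ be the vector of its maximal minors. These generate $\Fitt^0_\Lambda(X)$, and so have no common factor. For $u_1,\dots,u_g\in U$ we therefore have $u_1\wedge\dots\wedge u_g=fz$ with $f\in\Lambda$.

If $f$ were a unit, the $u_i$ would form a basis of $U$ at every prime of height at most one. Since $U$ is reflexive it would be free, and $X$ would have projective dimension at most two. So $f$ is never a unit. The image of $\bigwedge^gU$ at the level of $L$ is thus contained in $p\Z_pz_0$, where $z_0\ne0$ is the specialisation of $z$.

On the other hand, $\lambda_K(\chi)=\lambda_L(1)/\lambda_K(1)$ is a unit by \eqref{cnf}, so $\eta^\chi_{L/K,S}$ generates $\Z_pz_0$. As the projection from $U_{L_\infty,\chi}$ factors through $U$, the theorem follows.
\end{proof}

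\begin{remark}
These examples satisfy \cite[Hyp.~4.1]{BBS}. In them $U_{L_\infty,\chi}$ is not free, since otherwise the vector of minors over $L_\infty$ would lie in $\bigwedge^gU_{L_\infty,\chi}$. So the gap in \cite[Lem.~4.11]{BL} that is pointed out in \cite[Rem.~5.6]{BBS} cannot be filled in the above generality.
\end{remark}

\end{document}
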